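# Sampling in total variation up to the dynamical threshold: the random linear model and the $p$-spin glass

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the posterior of the random linear model, with any bounded product prior, can be sampled in polynomial time with vanishing total-variation error whenever state evolution has a unique, nondegenerate fixed point. This covers the regime below the AMP threshold. It also covers regimes in which diffusion samplers meet a first-order phase transition. The same method samples the Ising $p$-spin glass at every temperature above the dynamical transition. The main tool is a cavity method for equilibrium Glauber dynamics that remains valid at polynomial times.

## 1. Results

Let $P_0$ be a compactly supported law on $\mathbb R$ that is not a point mass. Fix $\alpha,\Delta>0$, let $M=\lfloor\alpha N\rfloor$, and observe $X\in\mathbb R^{M\times N}$ and
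$$y=X\theta+\sqrt\Delta\,w,\qquad \theta\sim P_0^{\otimes N},\quad X_{ai}\overset{iid}\sim\mathcal N(0,1/N),\quad w\sim\mathcal N(0,I).$$
Up to scaling, this is the model of Cui, Yu and Liu [1]. Let $\operatorname{mmse}(\gamma)$ be the Bayes risk for estimating $\tau\sim P_0$ from $\gamma\tau+\sqrt\gamma\,\mathsf Z$, where $\mathsf Z\sim\mathcal N(0,1)$. This function is smooth, and $-\operatorname{mmse}'$ is the expected squared posterior variance [19]. The state evolution of approximate message passing (AMP) iterates
$$\Psi(\gamma)=\frac{\alpha}{\Delta+\operatorname{mmse}(\gamma)} .$$

**Theorem 1.** *Suppose $\Psi$ has a unique fixed point $\gamma_*$, and $\Psi'(\gamma_*)<1$. Then there is an algorithm, running in expected polynomial time, whose output law satisfies*
$$\mathbb E\,d_{\rm TV}\big(\mu^{\rm alg}_{X,y},\ \mathbb P(\theta\in\cdot\mid X,y)\big)\to0 .$$

For almost every $\alpha$, the derivative condition follows from uniqueness. Indeed, the fixed points are the zeros of $f(\gamma)=\alpha/\gamma-\operatorname{mmse}(\gamma)-\Delta$, which goes from $+\infty$ to $-\Delta$. At a unique zero, either $f'<0$, which means $\Psi'<1$, or $f'=f''=0$. In the second case $\alpha$ is a critical value of $-\gamma^2\operatorname{mmse}'(\gamma)$, and these form a null set by Sard's theorem.

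The threshold $\Delta_{\rm AMP}$ of [1,3] is defined by uniqueness at all smaller noise levels. So for almost every $\alpha$, Theorem 1 covers **every $\Delta<\Delta_{\rm AMP}$**, as well as every other $\Delta$ with a unique fixed point.

The Ising $p$-spin glass is the measure $\mu_G\propto e^{H}$ on $\{\pm1\}^N$, where
$$H(\sigma)=\beta_N\sum_{|I|=p}G_I\sigma_I,\qquad \sigma_I=\prod_{i\in I}\sigma_i,\qquad \beta_N^2=\frac{\beta^2p!}{N^{p-1}},$$
and the $G_I$ are independent standard Gaussians. With $\mathsf g(\gamma)=\mathbb E\tanh(\gamma+\sqrt\gamma\,\mathsf Z)$, its dynamical threshold is
$$\beta_{\rm dyn}=\sup\{\beta:\ \mathsf g(p\beta^2q^{p-1})<q\ \text{ for all }q\in(0,1]\}.$$

**Theorem 2.** *For every $p\ge3$ and $\beta<\beta_{\rm dyn}$, there is an algorithm running in expected polynomial time with $\mathbb E\,d_{\rm TV}(\mu_G^{\rm alg},\mu_G)\to0$.*

We use real arithmetic. Sampling from a one-dimensional tilt $e^{a\tau-b\tau^2}P_0(d\tau)$, or computing its mean, counts as one operation.

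### Previous results

*Linear model.* Montanari and Wu [2] sample in normalized Wasserstein distance for large $\alpha$, and conjecture that sampling is possible up to the AMP threshold. For $\Delta<\Delta_{\rm AMP}$, [1] obtains relative entropy $o(N)$ with respect to a smoothed posterior. It also obtains a Wasserstein guarantee under an unproved covariance bound. The samplers for sparse priors in [4,5,6] have sample-size conditions that are not matched to the AMP threshold.

*$p$-spin glass.* Glauber dynamics is known to mix for $\beta\lesssim(p^3\log p)^{-1/2}$ [9]. El Alaoui, Montanari and Sellke [8] sample in normalized Wasserstein distance in a range $\beta\lesssim1/p$. In comparison, $\beta_{\rm dyn}\sim\sqrt{2\log p/p}$.

*The localization barrier.* A diffusion sampler needs a unique fixed point at every time along its path. Where this fails, it meets a first-order transition [7,8]. In the linear model this requirement is $\Psi'\le1$ on all of $[\gamma_*,\infty)$, which Theorem 1 does not need. In the $p$-spin glass the requirement fails strictly before $\beta_{\rm dyn}$. The best samplers for spherical $p$-spin models stop at this barrier [10]; see the account in [12]. The recent total-variation samplers for the Sherrington–Kirkpatrick model [11,12] and for $\mathbb Z_2$ synchronization [13] concern models without the barrier.

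*Sharpness and limits.* Both theorems reach the predicted limits of local algorithms [7,8]. When $\Psi$ has several stable fixed points, the prediction is that AMP is suboptimal or the posterior is shattered. For large $p$, shattering is proved to begin by $(1+o_p(1))\beta_{\rm dyn}$ [14], and shattering rules out stable samplers [8]. We prove no new lower bound. We also prove no mixing-time bound and no rate for the error, and our running-time exponents depend on the model parameters.

### Method

We reveal the data gradually and use a form of annealed importance sampling [15]. This does not require the chain to mix. It only requires the first two moments of the equilibrium dynamics to relax, in polynomial time, to precision $O(1/N)$. A bounded relative entropy is then removed by reweighting, as in [11,13].

To prove relaxation, we show that on any time scale where the autocorrelation is nearly constant, the cavity method [16] applies to the law of the chain (Proposition 6). The cavity equations then force the autocorrelation to be small. This gives a differential inequality in $\log(\text{time})$, and hence polynomial decay. The viewpoint is related to the locally stationary distributions of [17].

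Finally, an algorithmic use of Bolthausen's conditioning [18] reduces the linear model to a nearly centered model. The annealing path of that model has no phase transition.

**Notation.** $|\cdot|$ is the Euclidean or Hilbert–Schmidt norm, and $\|f\|=(\mathbb E|f|^2)^{1/2}$. We write $\nu f=\int f\,d\nu$, and $\operatorname{avg}$ for the average over $i\le N$. Superscripts $1,2$ denote independent samples under $\nu^{\otimes2}$. The vector $\sigma^{i,c}$ is $\sigma$ with coordinate $i$ set to $c$. Throughout, $N$ is large.

## 2. Weighted samplers

Let $\mathbb P$ be a joint law of a signal $\sigma$ and data $\mathcal D$, with posterior $\mu$. A *weighted sampler* outputs a pair $(\sigma,W)$ in expected polynomial time, with $W>0$ and
$$\mathbb E[Wf(\sigma)\mid\mathcal D]=Z\,\mu f\quad\text{for all }f .$$
The constant $Z=Z(\mathcal D)$ need not be known. Let $\mathbb P^*$ be the law of $(\mathcal D,\sigma,W)$ reweighted by $W/Z$. Its $(\sigma,\mathcal D)$-marginal is $\mathbb P$. Call the sampler *tight* if $W/Z$ is tight under $\mathbb P^*$ as $N\to\infty$. Since $\mathbb E^*[Z/W]=1$, the bound $\mathbb E^*\log(W/Z)\le C$ implies tightness.

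**Lemma 1.** *(a) A tight sampler yields a sampler with vanishing expected total-variation error.*

*(b) Suppose $\mathbb P$ is contiguous with respect to $\mathbb Q$, and the ratio of their posteriors is positive and efficiently computable up to a data-dependent factor. If $\mathbb Q$ has a tight sampler, so does $\mathbb P$.*

*Proof.* (a) Make $N$ independent runs and select one with probability proportional to its weight. Condition on $\mathcal D$ and normalize $Z=1$. By Jensen's inequality, the output lies in a set $A$ with probability
$$N\,\mathbb E\frac{W_1\mathbf 1_A(\sigma_1)}{\sum_lW_l}\ge\frac{N\,\mathbb E[W\mathbf 1_A\mathbf 1_{W\le\sqrt N}]}{\sqrt N+N-1}\ge\mu(A)-\mathbb P^*(W>\sqrt N\mid\mathcal D)-N^{-1/2}.$$

(b) Multiply $W$ by the posterior ratio. The normalized ratio has $\mathbb Q$-mean one, so it is tight under $\mathbb Q$. The old weight has the same conditional law given $(\sigma,\mathcal D)$ under $\mathbb P^*$ and $\mathbb Q^*$. By contiguity, both factors are tight under $\mathbb P^*$. ∎

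Suppose the data consist of batches $\mathcal D_0,\dots,\mathcal D_n$ that are independent given $\sigma$. For $k\ge1$, let $\mathcal D_k$ have density $\ell_k(\sigma)>0$ with respect to a fixed reference law. Let $\mu_k$ be the posterior given $\mathcal D_{\le k}$. Let $K_k$ be a Markov kernel that depends only on $\mathcal D_{\le k}$ and preserves $\mu_k$.

**Annealing.** Draw $\sigma^{(0)}\sim\mu_0$. For $k=1,\dots,n$:

1. Draw $N^2$ independent points from $K_{k-1}(\sigma^{(k-1)},\cdot)$.
2. Let $w_k$ be the average of $\ell_k$ over these points.
3. Select one of the points as $\sigma^{(k)}$, with probability proportional to $\ell_k$.

Output $\sigma^{(n)}$ and $W=\prod_kw_k$. Note that $w_k$, as a function of $\mathcal D_k$, is a probability density.

**Lemma 2.** *Annealing has the weighting property with $Z=\mu_0(\prod_k\ell_k)$. If $\bar\ell_k$ is any probability density for $\mathcal D_k$ determined by $\mathcal D_{<k}$, then*
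$$\mathbb E^*\log\frac WZ+\mathbb E\log\frac{Z}{\prod_k\bar\ell_k}\le\sum_k\mathbb E\,\chi^2(w_k\,\|\,\bar\ell_k).\tag{1}$$
*In the $k$-th term on the right, $(\sigma^{(k-1)},\mathcal D_{<k})$ has the law of $(\sigma,\mathcal D_{<k})$ under $\mathbb P$. Both terms on the left are relative entropies, hence nonnegative.*

*Proof.* Given the data and the past, $w_kf(\sigma^{(k)})$ has mean $K_{k-1}(\ell_kf)(\sigma^{(k-1)})$. The weighting property follows by induction.

Thus $\mathbb P^*$ is obtained by drawing $\mathcal D_1,\dots,\mathcal D_n$ from the reference laws and reweighting by $W$. The left side of (1) is $\sum_k\mathbb E^*\log(w_k/\bar\ell_k)$. In the $k$-th term, the later weights integrate to one, and the earlier weights give $(\sigma^{(k-1)},\mathcal D_{<k})$ the stated law. The term therefore equals $\mathbb E\,{\rm KL}(w_k\|\bar\ell_k)\le\mathbb E\chi^2(w_k\|\bar\ell_k)$. ∎

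## 3. Regular models and their dynamics

Put $o_if(\sigma)=\sup_{|c|\le L}|f(\sigma^{i,c})-f(\sigma)|$ and
$$\operatorname{Lip}f=\sup_{\sigma\in[-L,L]^N}\Big(\sum_io_if(\sigma)^2\Big)^{1/2}.$$

A *regular model* has independent coordinates $\sigma_i\sim\pi_i$, each centered and supported in $[-L,L]$, and posterior $\mu\propto e^H\prod_i\pi_i$. It comes with:

- an event $\Omega$ of the data, of probability at least $1-Ce^{-cN}$;
- a bounded deterministic feature vector $\varphi(\sigma)$ that contains $\sigma/\sqrt N$ as a block and satisfies $\operatorname{Lip}\langle x,\varphi\rangle\le C|x|/\sqrt N$ for every $x$;
- a vector $r(\sigma)=\Lambda\varphi(\sigma)$, where $\Lambda$ depends on the data and $\|\Lambda\|_{\rm op}\le C$ on $\Omega$.

We require three properties.

**(R1)** On $\Omega$, for $i\ne j$ we have $\partial_i\partial_jH=J_{ij}(\sigma)+O(1/N)$. Here $J_{ij}$ does not depend on $\sigma_i,\sigma_j$, $J_{ii}=0$, and $\|J(\sigma)\|_{\rm op}\le C$.

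**(R2)** The data are a function of $\sigma$ and an independent standard Gaussian vector $\mathsf G$. If two pairs $(\sigma,\mathsf G)$ and $(\tilde\sigma,\tilde{\mathsf G})$ produce data in $\Omega$, then
$$\operatorname{Lip}(H-\tilde H)\le C\big(d_{\rm Ham}(\sigma,\tilde\sigma)^{1/2}+|\mathsf G-\tilde{\mathsf G}|\big).$$

**(R3)** The *$i$-th cavity model* replaces $\pi_i$ by the point mass at $0$. Write $\mathbb Q$ for its law and $\sigma'$ for its signal. Its data split as $(\mathcal D',g)$, where $g$ is standard Gaussian and independent of $(\sigma',\mathcal D')$. Neither $H(\sigma')$ nor $r(\sigma')$ depends on $g$. With $\sigma=\sigma'+\tau e_i$, the density of $\mathbb P$ with respect to $\mathbb Q\otimes\pi_i(d\tau)$ is
$$B=\exp\big(\tau\langle g,r(\sigma')\rangle-\tfrac12\tau^2|r(\sigma')|^2+\zeta\big).$$
Here $|\zeta|\le C$ on $\Omega$, and $\sup_\tau|\zeta|=O(N^{-1/2})$ in every $L^m(\mathbb Q)$.

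All observables below have polynomially bounded moments, so $\Omega^c$ contributes exponentially small errors. We work on $\Omega$ without further comment. The following two examples, and their cavity models, are regular with uniform constants.

**The planted $p$-spin model.** Here $\sigma$ is uniform on $\{\pm1\}^N$ and $G_I=\mathsf G_I+\beta_N\sigma_I$, so the posterior is $\mu_G$. Take $r=\beta_N(\sigma_J)_{|J|=p-1}$ and $\varphi=(\sigma/\sqrt N,r)$.

Let $\Omega$ be the event that $G$, viewed as a symmetric tensor, has injective norm at most $C\sqrt N$. A net argument gives the required probability. Then (R1) holds with $J=\nabla^2H$. Property (R2) follows from $\operatorname{Lip}(H-\tilde H)\le C|G-\tilde G|$. Property (R3) holds with $\zeta=0$ and $g=(G_{J\cup\{i\}})_{J\not\ni i}$, padded with dummy Gaussians.

**The Wishart model.** Put $s=|\sigma|^2/N$ and $v=\sigma/\sqrt{N(\Delta+s)}$, so that $|v|\le1-c$. Fix $0<\eta\le1$. The data are $z\sim\mathcal N(\eta\sigma,\eta I)$ and a matrix $X$ with $n=aN\le\alpha N$ independent rows of law $\mathcal N(0,(I-vv^\top)/N)$. The log-likelihood relative to $\sigma=0$ is
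$$H(\sigma)=\langle z,\sigma\rangle-\frac\eta2|\sigma|^2-\frac{|X\sigma|^2}{2\Delta}+\frac n2\log\Big(1+\frac s\Delta\Big).$$
Take
$$\varphi=\Big(\sqrt\eta,\frac{\sigma}{\sqrt N}\Big),\qquad r=\Big(\sqrt\eta,-\frac{X\sigma}{\Delta\sqrt N}\Big),\qquad \Omega=\{\|X\|_{\rm op}\le C\}.$$
Then (R1) holds with $J$ the off-diagonal part of $-X^\top X/\Delta$. For (R2), write $X=N^{-1/2}\mathsf G(I-vv^\top)^{1/2}$ and use $\operatorname{Lip}(H-\tilde H)\le C(\sqrt N\|X-\tilde X\|_{\rm op}+|z-\tilde z|)$.

For (R3), let $X_i$ be the $i$-th column and $g=(z_i/\sqrt\eta,\sqrt NX_i)$. Expanding $H(\sigma)-H(\sigma')$ gives, with $s'=|\sigma'|^2/N$,
$$\zeta=\frac{\tau^2}2\Big(|r(\sigma')|^2-\eta-\frac{|X_i|^2}\Delta+\frac a{\Delta+s'}\Big)+O(1/N).\tag{2}$$
Under $\mathbb Q$, given $\sigma'$, the entries of $X\sigma'$ are independent $\mathcal N(0,s'\Delta/(\Delta+s'))$. So the bracket is centered and is $O(N^{-1/2})$ in every $L^m$.

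**The dynamics.** Let $\rho_j(\cdot|\sigma)$ be the conditional law of $\sigma_j$ under $\mu$, and let $E_j$ integrate against it. Glauber dynamics has generator $\mathcal L=\sum_j(E_j-I)$, semigroup $P_t$, and averaged Dirichlet form $\mathcal E(f)=\sum_j\|f-E_jf\|^2$. It can be simulated in both examples. In the Wishart model, the logarithmic term has bounded one-site oscillation and is handled by rejection.

For a time scale $\lambda$, put
$$K=(1-\lambda\mathcal L)^{-1/2},\qquad U=K^2 .$$
The kernel $K$ runs the chain for the random time $\lambda\mathsf Z^2/2$. The kernel $U$ runs it for an exponential time of mean $\lambda$. We will anneal with $K$ at $\lambda=N^A$, for a constant $A$.

Given $(\sigma,\mathcal D)\sim\mathbb P$, draw $\sigma^0\sim K(\sigma,\cdot)$ and set
$$\nu=K(\sigma^0,\cdot),\qquad\Sigma=\operatorname{Cov}_\nu(\varphi).$$
By reversibility, $(\sigma^0,\mathcal D)\sim\mathbb P$, and $\nu$ is the conditional law of $\sigma$ given $(\sigma^0,\mathcal D)$. Two independent samples from $\nu$ form a stationary step of $U$. We allow $\lambda=\infty$, which means $\nu=\mu$. The spectral theorem gives
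$$\|\nu F\|^2=\sup_f\big\{2\mathbb E\langle f,F\rangle-\|f\|^2-\lambda\mathcal E(f)\big\},\qquad\|\nu F-F(\sigma)\|^2\le\lambda\mathcal E(F).\tag{3}$$

## 4. Estimates at bounded times

**Lemma 3.** *We have $\operatorname{Lip}P_tf\le e^{Ct}\operatorname{Lip}f$. Under $P_t(\sigma,\cdot)$, the fourth central moment of $f$ is at most $C_t(\operatorname{Lip}f)^4$.*

*Proof.* This is a Bakry–Émery computation. By (R1), for $j\ne i$,
$$\frac{\rho_j(dc|\sigma^{i,b})}{\rho_j(dc|\sigma)}=1+(b-\sigma_i)J_{ij}(c-E_j\sigma_j)+O(J_{ij}^2+1/N),\tag{4}$$
and this ratio is bounded above and below.

Fix $b\in[-L,L]^N$. Put $d_if=f(\sigma^{i,b_i})-f(\sigma)$ and $\rho_j^i=\rho_j(\cdot|\sigma^{i,b_i})$. Also put $\Gamma f=\sum_j\int\rho_j(dc)(f(\sigma^{j,c})-f(\sigma))^2$. Then
$$\begin{aligned}d_i\mathcal Lf-\mathcal Ld_if=O(o_if)&+\sum_{j\ne i}\int(\rho_j^i-\rho_j)(dc)\,[d_if(\sigma^{j,c})-d_if(\sigma)]\\&+\sum_{j\ne i}\int(\rho_j^i-\rho_j)(dc)\,[f(\sigma^{j,c})-f(\sigma)].\end{aligned}$$
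The first sum is at most $C(\Gamma d_if)^{1/2}$ in absolute value. By (4), the second has $\ell^2$ norm over $i$ at most $C\operatorname{Lip}f$, because $J$ and $(J_{ij}^2+1/N)_{ij}$ have bounded operator norms.

Since $\mathcal L(f^2)=2f\mathcal Lf+\Gamma f$, the function $Y_t=\sum_i(d_iP_tf)^2$ satisfies $\partial_tY_t\le\mathcal LY_t+C(\operatorname{Lip}P_tf)^2$. Apply Duhamel's formula, take the supremum over $b$ and $\sigma$, and use Grönwall's inequality. This proves the first claim.

The martingale $P_{t-s}f(\sigma_s)$ therefore has jumps at most $C_t\operatorname{Lip}f$ and predictable quadratic variation at most $C_t(\operatorname{Lip}f)^2$. The Burkholder–Rosenthal inequality gives the second claim. ∎

**Lemma 4.** *Fix $T,\varepsilon>0$. Suppose $\|\nu\sigma\|^2\le\varepsilon^2N$ at some $\lambda\le T$. Then for all $\lambda\in[N^2,\infty]$ and all data-dependent matrices $\mathsf M$ with $\|\mathsf M\|_{\rm op}\le1$,*
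$$\mathbb E\,\nu^{\otimes2}\big(|\langle\sigma^1,\mathsf M\sigma^2\rangle|>4L\varepsilon N\big)\le C_{T,\varepsilon}N^{-2}.$$

*Proof.* Let $Y=|P_T\sigma|/\sqrt N$, viewed as a function of $(\sigma,\mathsf G)$. Since $e^{-2x}\le(1+x)^{-1}$, we have $\mathbb EY^2\le\varepsilon^2$.

For any $f$,
$$|f(\sigma)-f(\tilde\sigma)|\le2\,d_{\rm Ham}(\sigma,\tilde\sigma)^{1/2}\operatorname{Lip}f .$$
Indeed, among $m$ coordinates still to be changed, one changes $f$ by at most $m^{-1/2}\operatorname{Lip}f$. Also, $|(\mathcal L-\tilde{\mathcal L})f|\le C\operatorname{Lip}(H-\tilde H)\operatorname{Lip}f$. Apply these bounds to $P_t\langle x,\sigma\rangle$ for unit vectors $x$. By Lemma 3, Duhamel's formula and (R2),
$$|Y-\tilde Y|\le C_TN^{-1/2}\big(d_{\rm Ham}(\sigma,\tilde\sigma)^{1/2}+|\mathsf G-\tilde{\mathsf G}|\big).$$
The set $\{Y\le2\varepsilon\}\cap\Omega$ has probability at least $1/2$. Hamming concentration for product measures and Gaussian concentration now give $\mathbb P(Y>3\varepsilon)\le Ce^{-c_{T,\varepsilon}N}$.

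Realize $(\sigma^1,\sigma^2)$ as the stationary chain at times $0$ and $t$, where $t$ is exponential with mean $\lambda$. Then $\mathbb P(t<T)\le T/N^2$. Condition on the path up to time $t-T$. The conditional mean of $\langle\sigma^1,\mathsf M\sigma^2\rangle/N$ is at most $LY(\sigma_{t-T})$ in absolute value. Its conditional fourth central moment is $O_T(N^{-2})$ by Lemma 3. This proves the bound, and $\lambda=\infty$ follows by taking a limit. ∎

## 5. The dynamical cavity method

Fix a site $i$. Primes denote objects of the cavity model. In particular, $\nu'$ is generated from $\sigma'$ using $K'$, and $\Sigma'=\operatorname{Cov}_{\nu'}(\varphi)$. Under $\mathbb Q$ these are independent of $g$. Unless marked otherwise, $\mathbb E$ and $\|\cdot\|$ refer to $\mathbb P$.

### Hermite estimates

We use three site observables $\chi\in\{1,\tau,h\}$, where $h=\langle g,r\rangle-\tau|r|^2$ and $r=r(\sigma')$. Define
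$$A_\chi(r)=\int\chi\,e^{\tau\langle g,r\rangle-\tau^2|r|^2/2}\,\pi_i(d\tau)=\sum_{j\ge0}\frac{c_j(\chi)}{j!}\langle{\rm He}_j(g),r^{\otimes j}\rangle .$$
The Hermite coefficients are $c_j(1)=\pi_i(\tau^j)$, $c_j(\tau)=\pi_i(\tau^{j+1})$ and $c_j(h)=j\pi_i(\tau^{j-1})$. With $V_i=\pi_i(\tau^2)$, centering gives
$$c_0(\tau)=0,\qquad c_1(1)=0,\qquad c_1(\tau)=V_i,\qquad c_1(h)=1 .$$
By Jensen's inequality, $A_1\ge c>0$.

The density $\bar B=\int B\,d\pi_i$ is comparable to $A_1$, and equals $A_1+O(N^{-1/2})$ in $L^m(\mathbb Q)$. Hence, for $f$ not depending on $\tau$,
$$\|f\|^2\le C\,\mathbb E_{\mathbb Q}\|f\|_{L^4(g)}^2 .\tag{5}$$
If $f$ is also bounded and does not depend on $g$, then $\|f\|=\|f\|_{L^2(\mathbb Q)}+O(N^{-1/2})$, since $\mathbb E_gA_1=1$.

Fix a large constant $\kappa$, and collect all tensor powers of $\varphi$ in the bounded vector
$$\Phi=\big(\kappa^j\varphi^{\otimes j}/\sqrt{j!}\big)_{j\ge0}.$$

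**Lemma 5.** *Let $\varpi,\varpi_*$ be probability measures on cavity configurations, $\psi$ a vector-valued function, and $r_0$ a bounded vector, none depending on $g$. In $L^m(g)$, for $m\le64$:*

*(a) If $\psi\in\{1,\varphi,\varphi\otimes\varphi\}$, then $(\varpi-\varpi_*)[\psi A_\chi]=O(|(\varpi-\varpi_*)\Phi|)$.*

*(b) $\varpi[\psi(A_\chi-c_0)]=O\big((\varpi^{\otimes2}|\langle\psi^1,\psi^2\rangle\langle r^1,r^2\rangle|)^{1/2}\big)$.*

*(c) With $\mathring r=r-r_0$,*
$$\varpi\big[\psi\,(A_\chi(r)-A_\chi(r_0)-c_1\langle g,\mathring r\rangle)\big]=O\Big(|r_0|\,|\varpi[\psi\otimes\mathring r]|+\big(\varpi^{\otimes2}[|\langle\psi^1,\psi^2\rangle|\langle\mathring r^1,\mathring r^2\rangle^2]\big)^{1/2}\Big).$$

*Proof.* Gaussian hypercontractivity gives $\|\langle{\rm He}_j(g),T\rangle\|_{L^m}\le m^{j/2}\sqrt{j!}\,|T|$, also for vector-valued tensors $T$. We apply it term by term.

For (a), if $\psi=\varphi^{\otimes l}$, then
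$$|(\varpi-\varpi_*)[\psi\otimes r^{\otimes j}]|\le C^j\kappa^{-j-l}\sqrt{(j+l)!}\;|(\varpi-\varpi_*)\Phi| .$$
The resulting series converges for large $\kappa$.

For (b), use $|\varpi[\psi\otimes r^{\otimes j}]|^2=\varpi^{\otimes2}[\langle\psi^1,\psi^2\rangle\langle r^1,r^2\rangle^j]$.

For (c), telescope $r^{\otimes j}-r_0^{\otimes j}$ twice. This gives $j$ terms with one factor $\mathring r$ and all other factors $r_0$. It also gives $\binom j2$ terms with two factors $\mathring r$ and all other factors $r_0$ or $r$. Hence
$$|\varpi[\psi\otimes(r^{\otimes j}-r_0^{\otimes j})]|\le j|r_0|^{j-1}|\varpi[\psi\otimes\mathring r]|+C^j\big(\varpi^{\otimes2}[|\langle\psi^1,\psi^2\rangle|\langle\mathring r^1,\mathring r^2\rangle^2]\big)^{1/2}.\tag{6}$$
Now sum the Hermite series over $j\ge2$. ∎

### The cavity formula

Let $\varrho_i$ be the spectral measure of $\Phi-\mu'\Phi$ for $-\mathcal L'$, averaged under $\mathbb Q$. Define the autocorrelation and its logarithmic rate of decrease:
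$$D_i=\mathbb E_{\mathbb Q}|(\nu'-\mu')\Phi|^2=\int\frac{\varrho_i(d\omega)}{1+\lambda\omega},\qquad\delta_i=-\lambda\frac{dD_i}{d\lambda}=\int\frac{\lambda\omega\,\varrho_i(d\omega)}{(1+\lambda\omega)^2}.$$
Since $U'\Phi(\sigma')$ is the conditional mean of $\nu'\Phi$ given $(\sigma',\mathcal D')$,
$$\delta_i=\lambda\mathcal E'(U'\Phi)=\mathbb E_{\mathbb Q}|\nu'\Phi-U'\Phi(\sigma')|^2.\tag{7}$$
Our error parameters are
$$\mathfrak e_i^2=\delta_i+\lambda^{-1}+N^{-1},\qquad\mathfrak e^2=\operatorname{avg}\mathfrak e_i^2 .$$
At $\lambda=\infty$ both equal $1/N$.

**Proposition 6.** *Define the tilt $\tilde\nu$ of $\nu'$ by $\tilde\nu(\chi\psi)=\nu'(\psi A_\chi)/\nu'(A_1)$. For $\chi\in\{1,\tau,h\}$ and $\psi\in\{1,\varphi,\varphi\otimes\varphi\}$,*
$$\|\nu(\chi\psi)-\tilde\nu(\chi\psi)\|\le C\mathfrak e_i .$$

*Proof.* Evaluating $\psi$ at $\sigma'$ instead of $\sigma$ costs $O(N^{-1/2})$, so put $Y=\chi\psi(\sigma')$. At $\lambda=\infty$ the claim is Bayes' rule together with the bound on $\zeta$. For finite $\lambda$, let
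$$F(\sigma')=\frac{U'(\psi A_\chi)(\sigma')}{U'A_1(\sigma')} .$$
We bound the three terms in
$$\nu Y-\tilde\nu Y=(F-\tilde\nu Y)+(\nu F-F)+\nu(Y-F).$$

*First term.* By Lemma 5(a) and $A_1\ge c$, the ratio $\varpi(\psi A_\chi)/\varpi(A_1)$ is a Lipschitz function of $\varpi\Phi$ with values in $L^8(g)$. So (5) and (7) give
$$\|F-\tilde\nu Y\|^2+\mathbb E_{\mathbb Q}\big[A_1^2|F-\tilde\nu Y|^2\big]\le C\delta_i .\tag{8}$$

*Second term.* The function $F$ does not depend on $\tau$, and $\rho_j(\cdot|\sigma)\le C\rho_j(\cdot|\sigma')$ for $j\neq i$. Apply the same Lipschitz bound to each single-site difference of $F$. This gives $\mathcal E(F)\le C\mathcal E'(U'\Phi)$. By (3) and (7), $\|\nu F-F\|^2\le C\delta_i$.

*Third term.* Take any test function $f$, which may depend on all the data, and put $\bar f=E_if$. We claim
$$\mathbb E_{\mathbb Q}|\bar f|^2\le C\|f\|^2,\qquad\mathcal E'(\bar f)\le C\mathcal E(f).\tag{9}$$
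The first inequality follows from $\bar B\ge c$. For the second, (4) gives, for $j\ne i$,
$$|\bar f(\sigma^{j,c})-\bar f(\sigma)|^2\le C\,E_i|f(\sigma^{j,c})-f(\sigma)|^2+C(J_{ij}^2+N^{-2})\,E_i|f-\bar f|^2 .$$
Integrate against $\mathbb Q$ and $\rho_j(dc|\sigma')$, using $\bar B\ge c$ and $\rho_j(\cdot|\sigma')\le C\rho_j(\cdot|\sigma)$. Then sum over $j$, using $\sum_jJ_{ij}^2\le C$. This proves (9).

Let $T=\int B\,(Y-F)\,d\pi_i$. Then
$$\mathbb E\langle f,Y-F\rangle=\mathbb E\langle f-\bar f,Y-F\rangle+\mathbb E_{\mathbb Q}\langle\bar f,T\rangle .$$
The first term on the right is at most $C\mathcal E(f)^{1/2}$. Using (9), and (3) in both models, we obtain
$$\|\nu(Y-F)\|^2\le C/\lambda+C\,\mathbb E_{\mathbb Q}|\nu'T|^2 .$$
Finally, $T=\psi A_\chi-A_1F+O(N^{-1/2})$ in $L^2(\mathbb Q)$, and
$$\nu'(\psi A_\chi-A_1F)=\nu'\big(A_1(\tilde\nu Y-F)\big).$$
By Jensen's inequality and (8), this has second moment at most $C\delta_i$. ∎

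Let $m_i(\gamma)$ be the mmse function of $\pi_i$. It is $L^4$-Lipschitz.

**Corollary 7.** *Put $\gamma=|\nu r|^2$. Up to errors $O(\mathfrak e_i+\|\Sigma'\|)$,*
$$\nu\varphi=\nu'\varphi\ \text{ in }L^2,\qquad\mathbb E(\nu\tau)^2=V_i-\mathbb E\,m_i(\gamma),\qquad\mathbb E[\nu\tau\,\nu h]=\mathbb E[\gamma\, m_i(\gamma)].$$

*Proof.* Apply Lemma 5(c) with $r_0=\nu'r$. The choice $\psi=\varphi-\nu'\varphi$ gives $\tilde\nu\varphi=\nu'\varphi+O(|\Sigma'|)$. With Proposition 6, this is the first claim.

The choice $\psi=1$ gives $\nu'A_\chi=A_\chi(r_0)+O(|\Sigma'|)$. So, up to the stated error,
$$\mathbb E[\nu\tau\,\nu\chi]=\mathbb E_{\mathbb Q}\big[A_\tau(r_0)A_\chi(r_0)/A_1(r_0)\big].$$
Under the weight $A_1(r_0)$, the variable $x=\langle g,r_0\rangle$ is the output of the scalar channel of strength $\gamma'=|r_0|^2$. Let $\hat\tau$ be the posterior mean in that channel. For $\chi=\tau$ the integral over $g$ is $\mathbb E\hat\tau^2=V_i-m_i(\gamma')$. For $\chi=h$ it is $\mathbb E[\hat\tau(x-\gamma'\hat\tau)]=\gamma'm_i(\gamma')$. The first claim lets us replace $\gamma'$ by $\gamma$. ∎

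**Lemma 8.** *(a) For each $\varepsilon>0$ there is $T$ such that, for all large $N$, some $\lambda\le T$ satisfies $\mathfrak e^2+\|\Sigma\|^2+\operatorname{avg}\|\Sigma'\|^2\le\varepsilon^2$.*

*(b) If $\operatorname{avg}D_i\le C\mathfrak e^2$ for all $\lambda\ge N^2$, then there is a constant $A$ such that $\mathfrak e^2=O(1/N)$ at $\lambda=N^A$.*

*Proof.* (a) Let $\delta$ be the analogue of $\delta_i$ for the full model. We have $\int_0^\infty(\delta+\operatorname{avg}\delta_i)\,d\lambda/\lambda\le C$. So some $\lambda\in[\sqrt T,T]$ has $\delta+\operatorname{avg}\delta_i\le C/\log T$.

Decompose $\Sigma$ by conditioning on the running time $t$ of $K$. By Lemma 3, the covariance given $t$ has operator norm at most $C_t/N$. It also has bounded trace. Its contribution to $\|\Sigma\|$ therefore vanishes as $N\to\infty$, uniformly in $\lambda\le T$. The covariance of $P_t\varphi(\sigma^0)$ over $t$ has expected trace at most
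$$C\int\big[(1+2\lambda\omega)^{-1/2}-(1+\lambda\omega)^{-1}\big]\varrho(d\omega)\le C\int\frac{\sqrt{\lambda\omega}}{1+\lambda\omega}\,\varrho(d\omega)\le C\sqrt\delta .$$
The same argument applies to $\Sigma'$.

(b) For $D=\operatorname{avg}D_i$, the hypothesis gives $D\le-C\lambda D'+C/N$. Hence $D\le C/N+C(\lambda/N^2)^{-1/C}$. Finally, $\delta_i\le D_i$. ∎

## 6. Proof of Theorem 2

We first work in the planted model, uniformly over inverse temperatures in $[0,\beta]$. Put $R=\langle\sigma^1,\sigma^2\rangle/N$. Then $\langle r^1,r^2\rangle=p\beta^2R^{p-1}+O(1/N)$.

**The overlap is small.** Take $\lambda$ from Lemma 8(a), and put $q=|\nu\sigma|^2/N$. Since $\nu^{\otimes2}(R-q)^2\le C|\Sigma|$, Corollary 7 gives
$$\mathbb E\big[q-\mathsf g(p\beta^2q^{p-1})\big]\le C\sqrt\varepsilon .$$
Because $p\ge3$ and $\beta<\beta_{\rm dyn}$, the integrand is at least $cq$. So $\mathbb Eq$ can be made arbitrarily small. Lemma 4 now gives, for every $\varepsilon>0$,
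$$\mathbb E\nu^{\otimes2}(|R|>\varepsilon)\le C_\varepsilon N^{-2}\qquad(\lambda\ge N^2).\tag{10}$$
The same proof applies to each cavity model.

**The overlap is $O(N^{-1/2})$.** Let $\lambda\ge N^2$. For $l=1,2$, put
$$x_l=\mathbb E\nu^{\otimes2}R^l,\qquad x_l'=\operatorname{avg}\mathbb E_{\mathbb Q}\nu'^{\otimes2}R^l .$$
Since $\nu'\psi=\mathbb E_g[\nu'(A_1)\,\tilde\nu\psi]$, Jensen's inequality and Proposition 6 give $x_l'\le2x_l+C\mathfrak e^2$.

On the other hand, $x_l=\operatorname{avg}\|\nu(\sigma_i\psi)\|^2$ with $\psi=(\sigma/\sqrt N)^{\otimes(l-1)}$. Since $c_0(\tau)=0$, Proposition 6 and Lemma 5(b) give
$$x_l\le C\mathfrak e^2+C\operatorname{avg}\mathbb E_{\mathbb Q}\nu'^{\otimes2}|R|^{l+1}.$$
For $l=2$, (10) turns this into $x_2\le C\mathfrak e^2+C\varepsilon x_2'$, with $C$ independent of $\varepsilon$. Taking $\varepsilon$ small gives $x_2+x_2'\le C\mathfrak e^2$. The case $l=1$ then gives $x_1+x_1'\le C\mathfrak e^2$. Since $|\mu'\Phi|\ge1$,
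$$\operatorname{avg}D_i\le\operatorname{avg}\mathbb E_{\mathbb Q}\nu'^{\otimes2}\big[e^{\kappa^2\langle\varphi^1,\varphi^2\rangle}-1\big]\le C(x_1'+x_2'+1/N)\le C\mathfrak e^2 .$$
By Lemma 8(b), $x_2=O(1/N)$ at $\lambda=N^A$. Using (10) again, with $\varepsilon$ arbitrary, we get $\mathbb E\nu^{\otimes2}|R|^3=o(1/N)$.

**Annealing.** Split $G=N^{-1/2}\sum_{k=1}^NG^k$ by drawing independent standard Gaussian arrays $G^k$ conditioned on this sum. In the planted model, given $\sigma$, the $G^k$ are independent planted arrays at inverse temperature $\beta/\sqrt N$. Use them as the batches, with $\mathcal D_0$ empty, standard Gaussian reference laws and $\bar\ell_k=1$. Then $\mu_k$ is the planted model at $\beta\sqrt{k/N}$, and
$$\int\ell_k(\sigma^1)\ell_k(\sigma^2)=e^{\beta^2\xi_p},\qquad\xi_j=\frac{j!}{N^j}\sum_{|I|=j}\sigma_I^1\sigma_I^2 .$$
The recurrence $\xi_{j+1}=R\xi_j-j(N-j+1)N^{-2}\xi_{j-1}$ gives $|\xi_p|\le C(|R|+N^{-1/2})^p$. So each term on the right of (1) is at most
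$$CN^{-2}+C\,\mathbb E\nu^{\otimes2}(|R|+N^{-1/2})^3=o(1/N).$$
Both terms on the left of (1) therefore tend to zero. By Lemma 1(a), the first gives a sampler for the planted model. The second is the relative entropy of the planted law of $G$ with respect to its standard Gaussian law. By Pinsker's inequality, the guarantee transfers to standard Gaussian $G$. ∎

## 7. Sampling the Wishart model

Put $m=\operatorname{avg}m_i$ and $V=\operatorname{avg}V_i=m(0)$.

**Proposition 9.** *Given $L,\Delta,\alpha$ and $c_0\in(0,1)$, there are $\eta_0>0$ and $C$ with the following property. Suppose $0<\eta\le\eta_0$ and*
$$\frac\alpha{\Delta+m(\gamma)}-\frac\alpha{\Delta+V}\le(1-c_0)\gamma+\eta_0\quad\text{for all }\gamma\ge0,\tag{W1}$$
$$\alpha\operatorname{avg}V_i^2\le(1-c_0)(\Delta+V)^2.\tag{W2}$$
*Then the Wishart model has a weighted sampler with $\mathbb E^*\log(W/Z)\le C$.*

*Proof.* Both conditions persist with $a\le\alpha$ in place of $\alpha$. All the estimates below are therefore uniform in the number of rows. Put
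$$u_i=z_i-(X^\top X\sigma)_i/\Delta,\qquad b=\frac a{\Delta+V}-\eta .$$
By (2) and the concentration of $s$, we have $u_i=h-b\tau+O(N^{-1/2})$ in $L^2$.

**Step 1: overlaps are small.** With $\gamma=|\nu r|^2$, we have the exact identity
$$\operatorname{avg}\nu(\sigma_i)\nu(u_i)=\langle z,\nu\sigma\rangle/N-\Delta(\gamma-\eta).$$
The first term on the right has mean $\eta V$. Take $\lambda$ from Lemma 8(a) with error $\eta_0$, and evaluate the left side by Corollary 7. After rearranging,
$$\mathbb E\Big[(\Delta+m(\gamma))\Big(\gamma-\frac a{\Delta+m(\gamma)}+\frac a{\Delta+V}\Big)\Big]\le C\eta_0 .$$
By (W1), $\mathbb E\gamma\le C\eta_0$. Corollary 7 then gives $\|\nu\sigma\|^2\le C\eta_0N$. The same holds for the cavity models, which satisfy (W1) with $2\eta_0$.

From now on $\lambda\in[N^2,\infty]$, and $\varepsilon=C\eta_0^{1/4}$. Call a measure *good* if two independent samples from it satisfy
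$$|\langle\varphi^1,\varphi^2\rangle|+|\langle r^1,r^2\rangle|\le\varepsilon^2$$
with probability at least $1-1/N$. By Lemma 4 and Markov's inequality, each of $\nu',\mu',\mu$ is good with probability at least $1-C_\varepsilon/N$. Under a good measure, the means of $\varphi$ and $r$ have norm at most $2\varepsilon$.

The cavity quantities below are bounded in $L^m(g)$. So measures that are not good contribute at most $C_\varepsilon N^{-1/2}$ to their norms. Until $\varepsilon$ is fixed, only constants written $C_\varepsilon$ depend on it.

**Step 2: the covariance.** Put $\mathring\varphi=\varphi-\nu'\varphi$, $S=\Lambda\Sigma$ and $S'=\Lambda\Sigma'$. For good $\nu'$, Lemma 5(b,c) gives, in $L^m(g)$,
$$\begin{aligned}\nu'A_1&=1+O(\varepsilon),\\ \nu'[\mathring\varphi A_\chi]&=c_1(\chi)S'^\top g+O(\sqrt\varepsilon\,|\Sigma'|+N^{-1/2}),\\ \nu'[\mathring\varphi^{\otimes2}A_1]&=\Sigma'+O(\varepsilon|\Sigma'|+N^{-1/2}).\end{aligned}\tag{11}$$
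Recall that $c_1(1)=0$. Together with Proposition 6, (11) gives $\|\Sigma-\Sigma'\|\le C\sqrt\varepsilon\|\Sigma'\|+C_\varepsilon\mathfrak e_i$. For small $\varepsilon$, it follows that
$$\|\Sigma-\Sigma'\|\le C\mathfrak r_i,\qquad\text{where }\ \mathfrak r_i=\sqrt\varepsilon\,\|\Sigma\|+C_\varepsilon\mathfrak e_i,\quad\mathfrak r^2=\operatorname{avg}\mathfrak r_i^2 .$$

Next,
$$\operatorname{Cov}_{\tilde\nu}(\chi,\varphi)=\frac{\nu'[\mathring\varphi A_\chi]-\tilde\nu(\chi)\,\nu'[\mathring\varphi A_1]}{\nu'A_1}.$$
The difference $\operatorname{Cov}_\nu(\chi,\varphi)-\operatorname{Cov}_{\tilde\nu}(\chi,\varphi)$ equals
$$(\nu-\tilde\nu)(\chi\varphi)-(\nu\chi-\tilde\nu\chi)\,\nu\varphi-\tilde\nu\chi\,(\nu\varphi-\tilde\nu\varphi).$$
So Proposition 6 and (11) give, with $O(\mathfrak r_i)$ measured in $L^2$,
$$\begin{aligned}\operatorname{Cov}_\nu(\sigma_i,\varphi)&=V_i\,S'^\top g+O(\mathfrak r_i),\\\operatorname{Cov}_\nu(u_i,\varphi)&=(1-bV_i)\,S'^\top g+(1+|\tilde\nu h|)\,O(\mathfrak r_i).\end{aligned}\tag{12}$$
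Since $u$ is an affine function of $\sigma$, we also have the exact relations
$$-\Delta|S|^2=\operatorname{avg}\langle\operatorname{Cov}_\nu(\sigma_i,\varphi),\operatorname{Cov}_\nu(u_i,\varphi)\rangle,\qquad\operatorname{avg}|\operatorname{Cov}_\nu(u_i,\varphi)|^2\le C|\Sigma|^2.\tag{13}$$

Take expectations in the identity in (13), and substitute (12) one factor at a time. Replacing the first factor costs $O(\mathfrak r\|\Sigma\|)$, by the inequality in (13). Replacing the second then costs $O(\operatorname{avg}\mathfrak r_i\|\Sigma'\|)$, because (5) gives $\|(1+|\tilde\nu h|)S'^\top g\|\le C\|\Sigma'\|_{L^2(\mathbb Q)}$. For the main term, the first line of (11) gives
$$\|S'^\top g\|^2=\mathbb E_{\mathbb Q}\big[\nu'(\bar B)\,|S'^\top g|^2\big]=\|S\|^2+O\big(\mathfrak r_i(\|\Sigma\|+\mathfrak r_i)\big).$$
Altogether,
$$\|S\|^2=\frac{b\operatorname{avg}V_i^2-V}\Delta\,\|S\|^2+O\big(\mathfrak r(\|\Sigma\|+\mathfrak r)\big).\tag{14}$$

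By (W2), the coefficient on the right is at most $1-c_0$. The first line of (12) gives $\|\Sigma\|\le C(\|S\|+\mathfrak r)$. Combining these two facts, $\|\Sigma\|\le C\mathfrak r$. For small $\varepsilon$, we conclude that
$$\|\Sigma\|\le C_\varepsilon\mathfrak e,\qquad\|\Sigma'\|\le C_\varepsilon(\mathfrak e+\mathfrak e_i).\tag{15}$$
At $\lambda=\infty$, this shows that $\Sigma'_\infty=\operatorname{Cov}_{\mu'}(\varphi)$ satisfies $\|\Sigma'_\infty\|\le C_\varepsilon N^{-1/2}$.

**Step 3: the mean.** Put $x=(\nu-\mu)\varphi$ and $x'=(\nu'-\mu')\varphi$. Corollary 7 and (15) give $\|x-x'\|\le C_\varepsilon(\mathfrak e+\mathfrak e_i)$.

Apply Lemma 5(c) to both $\nu'$ and $\mu'$, with $\psi=1$ and $r_0=\mu'r$. When both measures are good,
$$(\nu'-\mu')A_\chi=c_1(\chi)\langle g,\Lambda x'\rangle+O(\varepsilon|x'|+|\Sigma'|+|\Sigma'_\infty|).$$
With $\tilde\mu$ the tilt of $\mu'$,
$$(\tilde\nu-\tilde\mu)\chi=\frac{(\nu'-\mu')A_\chi-\tilde\mu(\chi)\,(\nu'-\mu')A_1}{\nu'A_1}.$$
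Redefine $\mathfrak r_i=\varepsilon\|x\|+C_\varepsilon(\mathfrak e+\mathfrak e_i)$. Proposition 6, at $\lambda$ and at $\infty$, gives in $L^2$
$$(\nu-\mu)\sigma_i=V_i\langle g,\Lambda x'\rangle+O(\mathfrak r_i),\qquad(\nu-\mu)u_i=(1-bV_i)\langle g,\Lambda x'\rangle+O(\mathfrak r_i).$$
The average over $i$ of the product of the two left sides is exactly $-\Delta|\Lambda x|^2$. So (14) holds with $(\Lambda x,x)$ in place of $(S,\Sigma)$, and $\|x\|\le C(\|\Lambda x\|+\mathfrak r)$. As before, $\|x\|\le C_\varepsilon\mathfrak e$ for small $\varepsilon$.

**Step 4: decay.** Fix $\eta_0$, and hence $\varepsilon$, small enough for Steps 2, 3 and 5. Apply (6) with $\varphi$ in place of $r$ and $\mu'\varphi$ in place of $r_0$. This gives
$$D_i\le C\,\mathbb E_{\mathbb Q}\big(|x'|^2+|\Sigma'|^2+|\Sigma'_\infty|^2\big).$$
Hence $\operatorname{avg}D_i\le C\mathfrak e^2$. By Lemma 8(b), at $\lambda=N^A$,
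$$\|(\nu-\mu)\varphi\|^2+\|\Sigma\|^2\le C/N.\tag{16}$$

**Step 5: annealing.** Take $\mathcal D_0=z$, whose posterior is a product measure, and reveal the rows of $X$ one at a time. By (1), it suffices to choose $\bar\ell_k$ so that $\mathbb E\chi^2(w_k\|\bar\ell_k)\le C/N$.

Let $\mu$ be the current posterior, and let $c_2>0$ be a small constant depending only on $L$ and $\Delta$. Put $v_0=\mu(v)$ if $|\mu(v)|\le c_2$, and $v_0=0$ otherwise. Note that
$$v=\sigma/\sqrt{N(\Delta+V)}+O(|s-V|),\qquad\|s-V\|^2\le C/N .$$
By Step 1, $v_0=\mu(v)$ with probability $1-O(1/N)$. So (16) gives
$$\|\nu(v-v_0)\|^2+\|\nu(v-v_0)^{\otimes2}\|^2\le C/N.\tag{17}$$

Let $\bar\ell_k$ be the density of $\mathcal N(0,(I-v_0v_0^\top)/N)$, and change coordinates to make this law standard Gaussian. The law of the row given $\sigma$ becomes $\mathcal N(0,I+T)$, where
$$T=t_0t_0^\top-tt^\top,\qquad t=(I-v_0v_0^\top)^{-1/2}v,\qquad t_0=(I-v_0v_0^\top)^{-1/2}v_0 .$$
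For small $c_2$, we have $|T|\le1-c$.

Under $\mathcal N(0,I+T)$, the odd Hermite tensors have mean zero, and ${\rm He}_{2j}$ has mean $(2j-1)!!\operatorname{Sym}T^{\otimes j}$. Since $((2j-1)!!)^2\le(2j)!$, Parseval's identity gives
$$\begin{aligned}\mathbb E\chi^2(w_k\|\bar\ell_k)&\le CN^{-2}+\sum_{j\ge1}\mathbb E\nu^{\otimes2}\langle T^1,T^2\rangle^j\\&\le CN^{-2}+\|\nu T\|^2+C\,\mathbb E\nu^{\otimes2}\langle T^1,T^2\rangle^2 .\end{aligned}$$
With $\mathring t=t-t_0$, we have $-T=t_0\mathring t^\top+\mathring t\,t_0^\top+\mathring t\,\mathring t^\top$. Hence
$$|\langle T^1,T^2\rangle|\le C|\langle\mathring t^1,\mathring t^2\rangle|+2|\langle\mathring t^1,t_0\rangle\langle\mathring t^2,t_0\rangle| .$$
The last two terms in the $\chi^2$ bound are therefore at most $C(\|\nu\mathring t\|^2+\|\nu\mathring t^{\otimes2}\|^2)$. By (17), this is $O(1/N)$. ∎

## 8. Proof of Theorem 1

We reduce the linear model to the Wishart model in finitely many steps. Put $\gamma_0=0$ and
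$$\gamma_{k+1}=\Psi(\gamma_k),\qquad\eta_k=\gamma_{k+1}-\gamma_k,\qquad\Delta_k=\Delta+\operatorname{mmse}(\gamma_k),\qquad\omega_k=\eta_k\Delta_k^2/\alpha .$$
The sequence $\gamma_k$ increases strictly to $\gamma_*$. With $q_k=\Delta_k-\Delta_{k+1}>0$, direct substitution gives
$$\omega_0=\Delta_0,\qquad\omega_{k+1}=q_k-q_k^2/\Delta_k=q_k\Delta_{k+1}/\Delta_k .\tag{18}$$

**Auxiliary models.** Let $\theta\sim P_0^{\otimes N}$, and define successively
$$\hat\theta^k=\mathbb E[\theta\mid z^0,\dots,z^{k-1}],\qquad z^k\sim\mathcal N\big(\eta_k(\theta-\hat\theta^k),\eta_kI\big).$$
The observations $z^{<k}$ amount to a scalar channel of strength $\gamma_k$, so $\hat\theta^k$ is computed coordinatewise. Consider the row law
$$\sqrt N\,x_a\sim\mathcal N\Big(\frac{y_a\,\sigma}{\sqrt N(\Delta+s)},\ I-vv^\top\Big).\tag{19}$$
This is the law of $x_a\sim\mathcal N(0,I/N)$ conditioned on $\langle x_a,\sigma\rangle+\sqrt\Delta\,w_a=y_a$. With $\sigma=\theta-\hat\theta^k$, define two models.

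- In $\mathcal A_k$ the data are $z^{<k}$, an independent $y\sim\mathcal N(0,\omega_kI_{M-k})$, and $M-k$ independent rows (19).
- In $\mathcal B_k$ the data are $z^{\le k}$ and $M-k-1$ independent rows (19) with $y_a=0$.

Say that one model *reduces* to another if an efficient transformation of its data makes the joint law of $(\theta,\text{data})$ contiguous with respect to that of the second. The transformation may use fresh randomness, but the original data must remain recoverable. The second model may carry extra independent variables. This relation is transitive.

In each step below, we prove contiguity by bounding a conditional relative entropy by $O_{\mathbb P}(1)$. We condition on variables that have the same law in both models. We use repeatedly that averages of bounded i.i.d. variables are within $O_{\mathbb P}(N^{-1/2})$ of their means. In particular, $\Delta+s=\Delta_k+O_{\mathbb P}(N^{-1/2})$.

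**The linear model reduces to $\mathcal A_0$.** Replace $y$ by $y-X\hat\theta^0$. Given $\theta$, this vector is $\mathcal N(0,(\Delta+s)I)$. Given also $y$, the rows follow (19). The conditional relative entropy with respect to $\mathcal A_0$ is $O(N(\Delta+s-\Delta_0)^2)=O_{\mathbb P}(1)$.

**$\mathcal A_k$ reduces to $\mathcal B_k$.** Rotate the rows so that $y$ becomes $|y|e_1$, and keep the original $y$ as an extra variable. All rows except the first now have $y_a=0$. Set $z^k=\sqrt{\eta_kN}\,x_1$.

Condition on $(\theta,z^{<k},y)$. Since $|y|^2/N=\eta_k\Delta_k^2+O_{\mathbb P}(N^{-1/2})$, the Gaussian vector $\sqrt Nx_1$ has mean within distance $O_{\mathbb P}(1)$ of $\sqrt{\eta_k}\,\sigma$. Its covariance is $I-vv^\top$. So its relative entropy with respect to $\mathcal N(\sqrt{\eta_k}\,\sigma,I)$ is $O_{\mathbb P}(1)$.

**$\mathcal B_k$ reduces to $\mathcal A_{k+1}$.** Put $d=\hat\theta^{k+1}-\hat\theta^k$ and $\sigma_+=\sigma-d$. Then $|d|^2/N=q_k+O_{\mathbb P}(N^{-1/2})$ and $\langle d,\sigma_+\rangle/N=O_{\mathbb P}(N^{-1/2})$.

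Set $y=-Xd$. Then replace the component of each row along $d$ by a fresh $\mathcal N(0,1/N)$ variable. Given $(\theta,z^{\le k})$, the pairs $(y_a,\sqrt Nx_a)$ are i.i.d. centered Gaussian vectors. This is true both for the transformed model and for $\mathcal A_{k+1}$. By (18), both covariance matrices are within Hilbert–Schmidt distance $O_{\mathbb P}(N^{-1/2})$ of
$$\begin{pmatrix}\omega_{k+1}&q_k\sigma_+^\top/(\sqrt N\Delta_k)\\ q_k\sigma_+/(\sqrt N\Delta_k)&I-\sigma_+\sigma_+^\top/(N\Delta_k)\end{pmatrix}.$$
The covariance under $\mathcal A_{k+1}$ has a bounded inverse. So the relative entropy is $O_{\mathbb P}(1/N)$ per row, and $O_{\mathbb P}(1)$ in total.

**Conclusion.** The linear model thus reduces to $\mathcal B_k$ for every fixed $k$. Conditionally on $z^{<k}$, the model $\mathcal B_k$ is a Wishart model with $\eta=\eta_k$. Its priors $\pi_i$ are the centered scalar posteriors, whose supports are bounded uniformly in $k$. By the law of large numbers,
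$$m(\gamma)\to\operatorname{mmse}(\gamma_k+\gamma)\ \text{ locally uniformly},\qquad\frac{\alpha\operatorname{avg}V_i^2}{(\Delta+V)^2}\to\Psi'(\gamma_k).$$

The map $\Psi$ is bounded, has no fixed point above $\gamma_*$, and satisfies $\Psi'(\gamma_*)<1$. So there is $c_0>0$ with
$$\Psi(\gamma_*+\gamma)-\gamma_*\le(1-2c_0)\gamma\qquad\text{for all }\gamma\ge0 .$$
Since $\Psi$ is increasing,
$$\Psi(\gamma_k+\gamma)-\Psi(\gamma_k)\le(1-2c_0)\gamma+(\gamma_*-\gamma_{k+1}).$$

Take $\eta_0$ from Proposition 9. Fix $k$ so large that $\gamma_*-\gamma_k<\eta_0/2$ and $\Psi'(\gamma_k)<1-c_0$. Then $\eta_k\le\eta_0$, and (W1) and (W2) hold with probability tending to one. Here (W1) needs checking only for bounded $\gamma$, because its left side is at most $\alpha/\Delta$. By Proposition 9, $\mathcal B_k$ has a tight sampler.

The transformations leave the true posterior of $\theta$ unchanged. Both that posterior and the posterior of $\mathcal B_k$ have explicit positive unnormalized densities with respect to $P_0^{\otimes N}$. Lemma 1(b) gives a tight sampler for the linear model, and Lemma 1(a) completes the proof. ∎
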